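# Tensor Clustering Is as Hard as Planted Biclique

Claude

*Autonomous unpublished manuscript*

## Abstract

Efficient methods for tensor clustering and tensor PCA need a much larger signal-to-noise ratio (SNR) than the statistical limit. The reductions that explain this gap start from conjectures that are themselves about tensors, most often hypergraphic planted clique. We show that a planted clique conjecture for bipartite graphs is enough.

Our main result is a polynomial-time map from a Gaussian $n^{d-1}\times n$ matrix with a planted submatrix to an order-$d$ Gaussian tensor with a planted subtensor. At the spectral threshold, it loses only a logarithmic factor of signal. It follows unconditionally that this threshold can be beaten by a polynomial factor for the tensor if and only if it can be beaten for the matrix. It also follows that the bipartite planted clique conjecture implies the $n^{d/4}$ threshold of tensor PCA for every $d\ge3$.

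Under the partite form of the conjecture, we then determine the computational limit of heteroskedastic tensor clustering with $k$ clusters of size at least $s$. Up to logarithmic factors, the squared SNR must exceed
$$\min\big\{(\sqrt n/s)^{d},\ (\sqrt n/s)^{d-1},\ k^{d-1}\big\},$$
and we give a polynomial-time algorithm that attains this limit.

## 1 Introduction

The tensor block model (Wang and Zeng, 2019) describes multiway data whose indices form clusters along each mode. For an $n\times n\times n$ tensor with a bounded number of balanced clusters, exact clustering is statistically possible at an SNR of roughly $n^{-1}$. Efficient methods need roughly $n^{-3/4}$. Han et al. (2022) attained the latter level under homoskedastic noise. Zhou and Chen (2023) attained it under heteroskedastic noise by applying a spectral method to the unfoldings of the tensor.

The level $n^{-3/4}$ is known as the computational limit. Two questions about it have remained open.

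- *Where does the limit come from?* The lower bound of Han et al. (2022) assumes the hypergraphic planted clique (HPC) conjecture. So do the reductions to tensor PCA by Zhang and Xia (2018) and Brennan and Bresler (2020). These results explain one tensor barrier by assuming another. Luo and Zhang (2020) asked for a reduction from planted clique in graphs, so that tensor hardness could be deduced from matrix hardness.

- *What is the limit when clusters are many or small?* The guarantee of Zhou and Chen (2023) involves high powers of the number of clusters and of their imbalance. They leave open whether it can be improved for unbalanced clusters.

### 1.1 Main contributions

1. *A reduction from matrices to tensors.* Theorem 1 turns an $n^{d-1}\times n$ matrix with mean $\mathbf 1_Uv^\top$ into an order-$d$ tensor with mean proportional to $v^{\otimes d}$. Both have independent Gaussian noise and the same number of entries. At the threshold, this reverses the effect of unfolding (Corollary 1).

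2. *Tensor hardness from a graph problem.* The bipartite planted clique conjecture implies tight lower bounds for tensor PCA and for planted dense subhypergraphs (Corollary 2).

3. *The computational limit of tensor clustering.* Theorems 2 and 3 give lower and upper bounds that match up to logarithmic factors, for any number of clusters and any degree of imbalance.

Our assumptions concern bipartite graphs with unequal sides. We do not deduce them from planted clique in $G(n,1/2)$, and we do not prove the HPC conjecture itself. Section 6 discusses what remains of the question of Luo and Zhang.

**Paper organization.** Section 2 states the models and assumptions. Section 3 describes the algorithms, and Section 4 gives their guarantees. The proofs are in the appendices.

### 1.2 Notation

The order $d\ge3$ is fixed and $n$ is sufficiently large. The constants $C,c$, and those hidden in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $d$. Throughout,
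$$m=n^{d-1},\qquad \eta=1/\log n .$$
We identify an order-$d$ tensor with a vector in $\mathbb R^n\otimes\mathbb R^m$ and with an $n\times m$ matrix. The law $\mathcal N(M,I)$ is that of an array $M$ plus i.i.d. standard Gaussian noise.

We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor and for the spectral norm of a matrix. The Frobenius norm is $\|\cdot\|_{\rm F}$, and $\mathbf 1_U$ is the indicator vector of $U$. The relation $X\approx\mathcal L$ means that the law of $X$ is within total variation (TV) distance $O(\eta)$ of $\mathcal L$.

As usual for such reductions, algorithms know the problem parameters and may use real arithmetic, spectral decompositions and Gaussian samples. A testing problem is *solvable* if some randomized polynomial-time test has type I and type II errors tending to zero.

## 2 Problem formulation

### 2.1 Models

**Tensor block model.** We observe
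$$Y_{i_1,\dots,i_d}=S^\star_{z_1(i_1),\dots,z_d(i_d)}+E_{i_1,\dots,i_d},\qquad i_1,\dots,i_d\in[n].$$
Here $\mathcal S^\star\in(\mathbb R^k)^{\otimes d}$ is the core tensor and $z_1,\dots,z_d:[n]\to[k]$ are the cluster assignments. The noise entries are independent and satisfy $\mathbb E\exp(xE_{i_1,\dots,i_d})\le e^{x^2/2}$ for all real $x$. Their laws and variances are unknown and may differ. *Exact clustering* means recovering all $d$ partitions.

**Planted biclique.** We observe a bipartite graph with $m$ row vertices and $n$ column vertices. Under the null, edges appear independently with probability $1/2$. Under the alternative, all edges between a uniformly random set $U$ of $L$ rows and a uniformly random set $V$ of $K$ columns are added.

In the *partite* version, the columns are divided into $K$ known blocks of equal size. The set $V$ then contains one uniformly random column from each block.

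### 2.2 Assumptions and definitions

**Assumption 1 (bipartite planted clique).** The planted biclique problem with $m=n^{d-1}$ is not solvable along any sequence with $n\to\infty$, $L=o(\sqrt m)$ and $K=o(\sqrt n)$.

**Assumption 2 (partite form).** The same holds for the partite version.

These are the BPC and $k$-BPC conjectures of Brennan and Bresler (2020), restricted to one aspect ratio. Assumption 2 implies Assumption 1, since the columns can be permuted at random.

**Definition 1 (parameter class).** Let $\Delta_{\min}$ be the smallest Euclidean distance between two different slices of $\mathcal S^\star$ along the same mode. The class $\mathcal P(n,k,s,\Delta)$ consists of the block models with $k$ clusters per mode, each of size at least $s$, and with $\Delta_{\min}\ge\Delta$.

The noise level is normalized to one, so $\Delta$ is the SNR. In terms of the balance parameter $\beta$ of Zhou and Chen (2023), $s=\beta n/k$. We also define
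$$\rho=\sqrt n/s,\qquad \Psi=\min\{\rho^d,\ \rho^{d-1},\ k^{d-1}\}.$$

## 3 Algorithms

The input to the reduction is a matrix $A\sim\mathcal N(\mathbf 1_Uv^\top,I)$ in $\mathbb R^{m\times n}$. The numbers $L=|U|$ and $\|v\|^2$ are known.

We first split $A$ into $R$ independent *copies*, each with law $\mathcal N(\mathbf 1_U\theta^\top,I)$, where $\theta=v/\sqrt R$ (Lemma 2). The constant $R$ is the number of copies used below and depends only on $d$. Put
$$\kappa=\|\theta\|^2,\qquad \tau=\eta/\sqrt m,\qquad (w_1,w_2,w_3,w_4)=(3,4,5,-6).$$
The weights satisfy $\sum w_\ell=6$, $\sum w_\ell^2=86$ and $\sum w_\ell^3=0$.

### 3.1 Stage 1: lifting

Let $F:(\mathbb R^n)^p\to\mathbb R^m$ be multilinear, with $p\le 2d$.

> **Procedure $\mathsf{Lift}(F)$.**
> 1. Take unused copies $A^0$ and $A^{\ell,i}$ for $\ell\in[4]$ and $i\in[p]$.
> 2. Form $\Phi\in\mathbb R^{m\times m}$ with rows $\phi_z=\sum_{\ell}w_\ell F(A_z^{\ell,1},\dots,A_z^{\ell,p})$, where $A_z^{\ell,i}$ is row $z$ of $A^{\ell,i}$. If $\|\Phi\|>1$, replace $\Phi$ by $0$.
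> 3. Draw a standard Gaussian $Z\in\mathbb R^{n\times m}$ and return $(A^0)^\top\Phi+Z(I-\Phi^\top\Phi)^{1/2}$.

The first stage computes
$$\mathcal T_0=\mathsf{Lift}(F_0),\qquad F_0(x_2,\dots,x_d)=\tau\,x_2\otimes\cdots\otimes x_d .$$
This creates the signal $\theta^{\otimes d}$. It also inflates the noise on subspaces that depend on the unknown $\theta$.

### 3.2 Stage 2: cancelling the excess covariance

Let $\mathcal J=\{J\subsetneq[d]:1\in J\}$. Choose numbers $c_J\in[7\tau^2,8\tau^2]$ that satisfy, for every $J\in\mathcal J$,
$$86\tau^2-12c_J+(36L-86)\kappa^{|J|}c_J^2+86\sum_{J'\in\mathcal J,\ J'\supseteq J}(n+\kappa)^{|J'|}c_{J'}^2=0.\tag{1}$$
Appendix A shows that they exist and can be found by solving one quadratic equation at a time.

For $J\in\mathcal J$, put $j=|J|$ and order the modes so that those in $J$ come first, beginning with mode 1. Draw a standard Gaussian tensor $W_J$, viewed as an $n^j\times n^{d-j}$ matrix, and define
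$$F_J(x_2,\dots,x_j,y_1,\dots,y_j)=c_J\,x_2\otimes\cdots\otimes x_j\otimes W_J^\top(y_1\otimes\cdots\otimes y_j).$$
Compute $\mathcal T_J=W_J-\mathsf{Lift}(F_J)$ and restore the original order of the modes.

### 3.3 Full procedure

> **Algorithm 1 (matrix-to-tensor reduction).** Run both stages and return
> $$\mathcal T=(2^d-1)^{-1/2}\Big(\mathcal T_0+\sum_{J\in\mathcal J}\mathcal T_J\Big).$$

### 3.4 A clustering algorithm

The matching upper bound treats each mode separately. It compares two slices along directions computed from the other slices. Let $t=C_0\sqrt{\log n}$ and $\gamma=C_0\sqrt{nm}$, where $C_0$ is a large constant.

> **Algorithm 2 (leave-two-out clustering).** Let $Y\in\mathbb R^{n\times m}$ be the unfolding along the chosen mode. For each pair $i\ne j$, let $Y'$ be $Y$ without rows $i,j$, and do the following.
> 1. For each row $a$ of $Y'$, let $N_a$ contain the other rows $b$ of $Y'$ with $\|Y_a-Y_b\|\le4\sqrt m$. Set
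> $$\hat\sigma_a=\max_{b\in N_a}\ \min_{b'\in N_a\setminus\{b\}}\langle Y_a-Y_b,\ Y_a-Y_{b'}\rangle,$$
> or $\hat\sigma_a=0$ if $|N_a|<2$.
> 2. Let $\Pi$ project onto the eigenvectors of $G=Y'Y'^\top-\mathrm{diag}(\hat\sigma)$ with eigenvalues greater than $\gamma$.
> 3. Collect the coordinate vectors of $\mathbb R^m$, all vectors $Y'^\top(e_a-e_b)$, and all vectors $Y'^\top\Pi(e_a-e_b)$. Link $i$ and $j$ if $|\langle Y_i-Y_j,u\rangle|\le t\|u\|$ for every collected $u$.
>
> Return the connected components of the resulting graph.

## 4 Main theory

### 4.1 Theoretical guarantees for the reduction

**Theorem 1.** There is a constant $c_d>0$ with the following property. Run Algorithm 1 with parameters $1\le L\le\sqrt m$ and $\|v\|^2\le\sqrt n$.

(a) If $A\sim\mathcal N(0,I)$, then $\mathcal T\sim\mathcal N(0,I)$.

(b) If $A\sim\mathcal N(\mathbf 1_Uv^\top,I)$, for any $U$ of size $L$ and any $v$ of the given norm, then
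$$\mathrm{TV}\Big(\mathcal T,\ \mathcal N\Big(\frac{c_dL}{\sqrt m\log n}\,v^{\otimes d},\ I\Big)\Big)\le\frac{C}{\log n}.$$

When $L\asymp\sqrt m$ and $\|v\|^2\asymp\sqrt n$, the input signal has norm of order $n^{d/4}$. The output signal then has norm of order $n^{d/4}/\log n$. Hence almost no signal is lost, although the output mean is nonlinear in $v$.

For the first consequence, fix $\varepsilon\in(0,1/2)$ and put $K=\lfloor n^{1/2-\varepsilon}\rfloor$. Consider testing $\mathcal N(0,I)$ against each of the following alternatives, in which all sets are uniformly random and independent.

- $\mathsf{Tensor}_d(\varepsilon)$: the tensor $\mathcal N(n^{-\varepsilon}\mathbf 1_{V_1}\otimes\cdots\otimes\mathbf 1_{V_d},I)$, with $V_i\subset[n]$ and $|V_i|=K$.
- $\mathsf{Matrix}_d(\varepsilon)$: the $m\times n$ matrix $\mathcal N(n^{-\varepsilon}\mathbf 1_U\mathbf 1_V^\top,I)$, with $|U|=K^{d-1}$ and $|V|=K$.

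The second problem is the unfolding of the first with its rows shuffled, so it retains no tensor structure.

**Corollary 1 (unconditional equivalence).** $\mathsf{Tensor}_d(\varepsilon)$ is solvable for some $\varepsilon>0$ if and only if $\mathsf{Matrix}_d(\varepsilon')$ is solvable for some $\varepsilon'>0$.

**Corollary 2 (tensor hardness from graphs).** Under Assumption 1, neither of the following problems is solvable.

(a) *Tensor PCA:* testing $\mathcal N(0,I)$ against $\mathcal N(\lambda x^{\otimes d},I)$, where $x$ is uniform on the unit sphere of $\mathbb R^n$ and $0\le\lambda\le n^{d/4}/\log^{2d+2}n$.

(b) *Planted dense subhypergraph:* detecting, in a random $d$-uniform hypergraph on $n$ vertices with edge probability $1/2$, a random set of $K=o(\sqrt n)$ vertices with internal edge probability $1/2+\log^{-(d+3)}n$.

Spectral methods solve these problems when $\lambda/n^{d/4}$, respectively $K/\sqrt n$, is polylogarithmically large. Both bounds are therefore tight up to logarithmic factors.

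**Proof highlights.** The sum $\sum_zA_z^{\otimes d}$ has the desired signal but far from Gaussian noise. We use independent copies and keep the construction linear in one of them, so that the noise from that copy can be completed to an exact Gaussian. What remains is the fluctuation of the $L$ planted rows.

The weights $(3,4,5,-6)$ make the third moments of this fluctuation vanish. This yields a central limit theorem in TV distance, even though $L$ is much smaller than the dimension. The limiting covariance lies in a fixed-dimensional algebra generated by $\theta\theta^\top$ acting on the different modes. Stage 2 cancels it without estimating $\theta$.

### 4.2 The computational limit of exact clustering

**Theorem 2 (lower bound).** Suppose Assumption 2 holds. Let $k,s\ge2$ be any sequences with $ks\le n/2$, and let
$$\Delta^2\le\Psi/\log^{6d+5}n .$$
Then no randomized polynomial-time algorithm achieves exact clustering with probability tending to one uniformly over $\mathcal P(n,k,s,\Delta)$. This holds even for i.i.d. Gaussian noise.

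**Theorem 3 (upper bound).** Let $k,s\ge2$ and $\Delta^2\ge C\Psi\log n$ for a large enough constant $C$. For every model in $\mathcal P(n,k,s,\Delta)$, Algorithm 2 achieves exact clustering with probability at least $1-O(n^{-10})$.

Algorithm 2 does not need to know $k$ or $s$. It requires no condition on the singular values of the core.

**Comparison with Zhou and Chen (2023).** For $d=3$, the computational limit of the SNR is
$$\min\big\{(k/\beta)^{3/2}n^{-3/4},\ \ (k/\beta)\,n^{-1/2},\ \ k\big\}$$
up to logarithmic factors. Their general guarantee (Theorem 4 there) requires $n\gtrsim k^4/\beta^2$ and an SNR of order at least
$$k^{9/2}\beta^{-5/2}n^{-3/4}\log n+k^9\beta^{-5}n^{-1}\sqrt{\log n}.$$
Theorems 2 and 3 thus settle their question about imbalance for cubic tensors with sub-Gaussian noise. Their theory also covers unequal dimensions, heavier tails and an unknown noise level, which Theorem 3 does not.

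**Comparison with earlier lower bounds.** Han et al. (2022) treat a bounded number of balanced clusters. Luo and Zhang (2022) obtain the threshold $\min\{\rho^d,1\}$ for a sparse rank-one model, which agrees with $\Psi$ for bounded $k$. Both results assume the HPC conjecture.

## 5 Related work

Tensor PCA was introduced by Richard and Montanari (2014). Its threshold is supported by results on sum-of-squares relaxations (Hopkins et al., 2015) and low-degree polynomials (Kunisky et al., 2019; Fu and Sohn, 2026). Li (2025) shows that every constant multiple of the threshold is attainable in polynomial time.

Brennan and Bresler (2020) show that a partite hypergraph conjecture is the strongest of their assumptions. They use it for tensor PCA and use the bipartite conjectures for other problems, as do Lou et al. (2025). Bresler and Harbuzova (2026) reduce planted XOR problems to tensor PCA and give reductions that lower the tensor order. Theorem 1 raises the order from two to $d$. Its closest predecessor is the reduction of Bresler and Harbuzova (2025) from spiked covariance to spiked Wigner matrices, which also removes dependence from products of the data but stays at order two.

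Several tools below are borrowed. Turning bits into Gaussians is due to Ma and Wu (2015) and Brennan et al. (2018), and Gaussian cloning appears in the latter. Completing noise to identity covariance, and spreading a partite signal with a design matrix, follow Brennan and Bresler (2020).

For clustering, the first two terms of $\Psi$ correspond to known rates for high-dimensional mixtures (Giraud and Verzelen, 2019; Even et al., 2024). Four-point statistics and neighbor-based variance estimates were used by Bunea et al. (2016). Theorem 3 combines these ideas to show that Theorem 2 is tight.

## 6 Discussion

Corollary 1 shows that the computational barrier for planted subtensors is the same as the barrier for planted submatrices in long matrices. In its Gaussian form, the question of Luo and Zhang (2020) therefore becomes a question about matrices alone: does hardness for $n\times n$ matrices imply hardness for $n^{d-1}\times n$ matrices? We leave this open.

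Three other problems remain. Corollary 2(b) produces a dense subhypergraph, and we do not know how to produce a complete one. We do not know whether Theorem 2 holds under Assumption 1 alone. Finally, our reduction does not reach very sparse Bernoulli tensors.

## A Proof of Theorem 1

Write $Q=\theta\theta^\top$, and recall that $\kappa\le\sqrt n$. Let $g_1,\dots,g_p$ be independent standard Gaussian vectors. For multilinear $F$, set
$$f^0=F(g_1,\dots,g_p),\qquad f=F(\theta+g_1,\dots,\theta+g_p).$$
Call $F$ *admissible* if

- (A1) $\|F(x_1,\dots,x_p)\|\le\eta\prod_i(\|x_i\|/\sqrt n)$ for all $x_1,\dots,x_p$;
- (A2) $\|\mathbb E f^0f^{0\top}\|\le\eta^2/m$;
- (A3) $\|\mathbb E ff^\top\|_{\rm F}\le2^d\eta^2/\sqrt m$.

### A.1 A key lemma

**Lemma 1.** Under the null, $\mathsf{Lift}(F)\sim\mathcal N(0,I)$ for every $F$. Under the alternative, uniformly over admissible $F$,
$$\mathsf{Lift}(F)\approx\mathcal N\big(6L\,\theta\otimes F(\theta,\dots,\theta),\ \ I+86L\,Q\otimes\mathrm{Cov}(f)\big).$$

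*Proof.* **Step 1: completing the noise.** The copy $A^0$ is independent of $\Phi$. Given $\Phi$, the output has independent Gaussian rows with covariance $\Phi^\top\Phi+(I-\Phi^\top\Phi)=I$. Its conditional mean is zero under the null, which proves the first claim. Under the alternative, the conditional mean is $\theta\mathbf 1_U^\top\Phi$.

Next we bound the probability that $\Phi$ is replaced by zero. Before this replacement, $\Phi=\sum_\ell w_\ell\Phi_\ell$. The rows of $\Phi_\ell$ are independent, distributed as $f$ on $U$ and as $f^0$ elsewhere. By (A2) and (A3),
$$\|\mathbb E\Phi_\ell^\top\Phi_\ell\|\le\eta^2+L\cdot2^d\eta^2/\sqrt m\lesssim\eta^2 .$$
By (A1) and Gaussian concentration, the largest squared row norm has expectation $O(\eta^2)$. Lemma 3 gives $\mathbb E\|\Phi\|^2\lesssim\eta^2\log n=\eta$. Hence $\mathbb P(\|\Phi\|>1)\lesssim\eta$.

It follows that, up to TV distance $O(\eta)$, the output is
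$$6L\,\theta\otimes F(\theta,\dots,\theta)+\sum_{z\in U}\xi_z+\mathcal G .\tag{2}$$
Here $\mathcal G$ is an independent standard Gaussian tensor, and the $\xi_z$ are independent copies of
$$\xi=\sum_{\ell=1}^4w_\ell\,\theta\otimes\big[F(\theta+g_1^\ell,\dots,\theta+g_p^\ell)-F(\theta,\dots,\theta)\big].$$

**Step 2: moments of $\xi$.** The four brackets are i.i.d., and they are centered by multilinearity. Since $\sum w_\ell^3=0$, we have
$$\mathbb E\xi=0,\qquad \mathbb E\xi^{\otimes3}=0,\qquad \Sigma:=\mathrm{Cov}(\xi)=86\,Q\otimes\mathrm{Cov}(f).$$
Thus $\xi$ and $\zeta\sim\mathcal N(0,\Sigma)$ have the same moments up to order three. Since $0\preceq\mathrm{Cov}(f)\preceq\mathbb Eff^\top$, condition (A3) gives
$$\|\Sigma\|_{\rm F}\lesssim\eta^2\sqrt{n/m}.\tag{3}$$

**Step 3: exponential moments of the overlap.** Let $\Omega$ be the event that $\|g_i^\ell\|\le2\sqrt n$ for all $i,\ell$, and put $\bar\xi=\xi\mathbf 1_\Omega$. Then $\mathbb P(\Omega^c)\lesssim e^{-n/2}$, and (A1) gives $\|\bar\xi\|\lesssim\eta\sqrt\kappa$. By (A1) and Cauchy–Schwarz,
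$$\|\mathbb E\bar\xi^{\otimes j}-\mathbb E\zeta^{\otimes j}\|\le\mathbb E\big[\|\xi\|^j\mathbf 1_{\Omega^c}\big]\le e^{-cn},\qquad j=1,2,3.\tag{4}$$

Let primes denote independent copies. We claim that
$$\mathbb Ee^{2|\langle\bar\xi,\bar\xi'\rangle|}\le C,\qquad \mathbb Ee^{2|\langle\zeta,\zeta'\rangle|}\le C.\tag{5}$$
For the first bound, condition on $y=\bar\xi'$ and expand $\langle\xi,y\rangle$ by multilinearity. There are at most $4\cdot2^p$ terms, and each contains at least one Gaussian argument $g$. Write such a term as $\langle a,g\rangle$, where $a$ depends only on $y$ and the other arguments. When those arguments have norm at most $2\sqrt n$, condition (A1) gives
$$\|a\|\lesssim\eta\sqrt\kappa\,\|y\|/\sqrt n\lesssim\eta^2\kappa/\sqrt n\le\eta^2 .$$
Apply Hölder's inequality across the terms and integrate each one over its $g$. This proves the first bound.

The second bound follows from (3) and the identity $\mathbb Ee^{\pm2\langle\zeta,\zeta'\rangle}=\det(I-4\Sigma^2)^{-1/2}$.

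**Step 4: replacing one summand.** For a random vector $x$ independent of $\mathcal G$, the density of $x+\mathcal G$ relative to $\mathcal N(0,I)$ is $h_x(y)=\mathbb E\exp(\langle x,y\rangle-\|x\|^2/2)$. By (5), $h_{\bar\xi}$ and $h_\zeta$ are square integrable under $\mathcal N(0,I)$. Parseval's identity for Hermite polynomials gives
$$\|h_{\bar\xi}-h_\zeta\|_{L^2}^2=\sum_{j\ge1}\frac{\|\mathbb E\bar\xi^{\otimes j}-\mathbb E\zeta^{\otimes j}\|^2}{j!}.$$
The terms with $j\le3$ are bounded by (4). For the others, use $\|\mathbb Ex^{\otimes j}\|^2=\mathbb E\langle x,x'\rangle^j$. For $x\in\{\bar\xi,\zeta\}$, Cauchy–Schwarz and (5) yield
$$\sum_{j\ge4}\frac{\mathbb E\langle x,x'\rangle^j}{j!}\le\mathbb E\big[\langle x,x'\rangle^4e^{|\langle x,x'\rangle|}\big]\lesssim\big(\mathbb E\langle x,x'\rangle^8\big)^{1/2}\lesssim\|\Sigma\|_{\rm F}^4 .$$
The last step is Gaussian hypercontractivity. Indeed, $|\langle\bar\xi,\bar\xi'\rangle|\le|\langle\xi,\xi'\rangle|$, and both $\langle\xi,\xi'\rangle$ and $\langle\zeta,\zeta'\rangle$ are Gaussian polynomials of bounded degree with second moment $\|\Sigma\|_{\rm F}^2$. The TV distance is at most the $L^2$ distance of the relative densities, so
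$$\mathrm{TV}(\xi+\mathcal G,\ \zeta+\mathcal G)\lesssim\|\Sigma\|_{\rm F}^2+e^{-cn}.$$

**Step 5: replacing all summands.** Replace the $\xi_z$ in (2) by independent copies of $\zeta$, one at a time. Adding an independent vector cannot increase TV distance. By (3), the total error is at most
$$CL\big(\eta^4n/m+e^{-cn}\big)\lesssim\eta^4,$$
because $L\le\sqrt m$ and $m\ge n^2$. ∎

### A.2 Main steps for proving Theorem 1

Under the null, Lemma 1 shows that every call to $\mathsf{Lift}$ returns a standard Gaussian tensor, conditionally on its argument. Hence $\mathcal T_0+\sum_J\mathcal T_J$ is a sum of $1+2|\mathcal J|=2^d-1$ independent standard Gaussian tensors. This proves (a), once the $c_J$ are defined in Step 1.

For (b), let $Q_J$ act as $Q$ on the modes in $J$ and as the identity on the other modes. Put $B=I+Q$. We will use
$$Q_J^2=\kappa^{|J|}Q_J,\qquad \|Q\|_{\rm F}\le\|B\|_{\rm F}\le2\sqrt n,\qquad n^d\le m^{3/2}.$$

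**Step 1: solving (1).** For $J\in\mathcal J$, we have $L\kappa^{|J|}\le m$ and $(n+\kappa)^{|J|}\le2^dm$. If all coefficients lie in $[7\tau^2,8\tau^2]$, the quadratic terms of (1) are therefore $O(m\tau^4)=O(\eta^2\tau^2)$.

Proceed in decreasing order of $|J|$. Given the $c_{J'}$ with $J'\supsetneq J$, the left side of (1) is positive at $c_J=7\tau^2$ and negative at $c_J=8\tau^2$. It has a root between these values.

**Step 2: the law of $\mathcal T_0$.** For $F_0$, we have $\mathbb Ef^0f^{0\top}=\tau^2I$ and $\mathbb Eff^\top=\tau^2B^{\otimes(d-1)}$, and (A1) holds with equality. So $F_0$ is admissible. Moreover,
$$Q\otimes\mathrm{Cov}(f)=\tau^2Q\otimes\big(B^{\otimes(d-1)}-Q^{\otimes(d-1)}\big)=\tau^2\sum_{J\in\mathcal J}Q_J .$$
Lemma 1 gives
$$\mathcal T_0\approx\mathcal N\Big(6L\tau\,\theta^{\otimes d},\ I+86L\tau^2\sum_{J\in\mathcal J}Q_J\Big).\tag{6}$$

**Step 3: admissibility of $F_J$.** Fix $J$, and write $W=W_J$, $j=|J|$ and $r=n^{d-j}$. Note that $n\le r\le m$, $n^j\le m$ and $c_J\le8\eta^2/m$.

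For (A1), the usual net argument for Gaussian tensors gives
$$\mathbb E\sup_{\|y_i\|\le1}\|W^\top(y_1\otimes\cdots\otimes y_j)\|\lesssim\sqrt n+\sqrt r\lesssim\sqrt r .$$
The supremum of $\|F_J\|$ over arguments of norm $\sqrt n$ therefore has expectation at most
$$Cc_Jn^{j-1/2}\sqrt r=Cc_Jn^{(d+j-1)/2}\lesssim\eta^2.$$

For (A2), the second moment matrix given $W$ is $c_J^2\,I\otimes W^\top W$. Its norm has expectation at most $Cc_J^2(n^j+r)\lesssim\eta^4/m$.

For (A3), the second moment matrix given $W$ is $c_J^2\,B^{\otimes(j-1)}\otimes W^\top B^{\otimes j}W$. For any symmetric $H$, computing the variance of each entry gives
$$\mathbb E\|W^\top HW-\mathrm{tr}(H)I_r\|_{\rm F}^2=(r^2+r)\|H\|_{\rm F}^2 .$$
Consequently, for $H\in\{B,Q\}$,
$$\mathbb E\big\|H^{\otimes(j-1)}\otimes\big(W^\top H^{\otimes j}W-(\mathrm{tr}H)^jI_r\big)\big\|_{\rm F}\lesssim n^{j-1/2}r=n^{d-1/2}.\tag{7}$$
Also, $\|B^{\otimes(j-1)}\otimes(\mathrm{tr}B)^jI_r\|_{\rm F}\lesssim n^j\sqrt m\le m^{3/2}$. The left side of (A3) thus has expectation at most $Cc_J^2m^{3/2}\lesssim\eta^4/\sqrt m$.

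By Markov's inequality, $F_J$ is admissible with probability $1-O(\eta)$.

**Step 4: the law of $\mathcal T_J$.** We have $\theta\otimes F_J(\theta,\dots,\theta)=c_JQ_JW$. Conditionally on any $W$ for which $F_J$ is admissible, Lemma 1 gives
$$\mathcal T_J\approx\mathcal N\big((I-6Lc_JQ_J)W,\ \Gamma_W\big),$$
where
$$\Gamma_W=I+86Lc_J^2\,Q\otimes\big[B^{\otimes(j-1)}\otimes W^\top B^{\otimes j}W-Q^{\otimes(j-1)}\otimes W^\top Q^{\otimes j}W\big].$$
The expectation of this matrix over $W$ is
$$\Gamma=I+86Lc_J^2\Big[(n+\kappa)^j\sum_{J'\in\mathcal J,\ J'\subseteq J}Q_{J'}-\kappa^jQ_J\Big].$$
By (7),
$$\mathbb E\|\Gamma_W-\Gamma\|_{\rm F}\lesssim Lc_J^2\kappa\, n^{d-1/2}\lesssim\eta^4n^d/m^{3/2}\le\eta^4 .$$
Both matrices dominate $I$. By Lemma 2(c), replacing $\Gamma_W$ with $\Gamma$ costs $O(\eta^4)$ in TV distance. We can then integrate over the Gaussian tensor $W$ to get
$$\mathcal T_J\approx\mathcal N\big(0,\ I-12Lc_JQ_J+36L^2c_J^2\kappa^jQ_J+\Gamma\big).\tag{8}$$

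**Step 5: summing the terms.** The tensors $\mathcal T_0$ and $\mathcal T_J$, $J\in\mathcal J$, are independent. Add the covariances in (6) and (8). The identity terms sum to $(2^d-1)I$. The coefficient of each $Q_J$ is $L$ times the left side of (1), so it vanishes. Therefore
$$\mathcal T\approx\mathcal N\big(6L\tau(2^d-1)^{-1/2}\theta^{\otimes d},\ I\big).$$
This is (b), with $c_d=6R^{-d/2}(2^d-1)^{-1/2}$. ∎

## B Proofs of Corollaries 1 and 2

**Proof of Corollary 1.** Unfolding an instance of $\mathsf{Tensor}_d(\varepsilon)$ and shuffling its $m$ rows gives an instance of $\mathsf{Matrix}_d(\varepsilon)$. This proves one direction.

Conversely, suppose $\mathsf{Tensor}_d(\varepsilon)$ is solvable, and put $\varepsilon'=\varepsilon/(2d)$. Apply Theorem 1 to an instance of $\mathsf{Matrix}_d(\varepsilon')$. Under the alternative, the output is close to $\mathcal N(\nu\mathbf 1_V^{\otimes d},I)$ with
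$$\nu\asymp n^{-(2d-1)\varepsilon'}/\log n .$$
In particular, $\nu\ge n^{-\varepsilon}$ for large $n$.

Choose $N\ge n$, polynomial in $n$, with $\lfloor N^{1/2-\varepsilon}\rfloor=|V|$. Pad the tensor with fresh noise to side length $N$, lower its amplitude to $N^{-\varepsilon}$ by Lemma 2(b), and permute each mode independently. Under both hypotheses, the result is within $o(1)$ of $\mathsf{Tensor}_d(\varepsilon)$ in dimension $N$. ∎

**Proof of Corollary 2.** Take a planted biclique instance with $L=\lfloor\eta\sqrt m\rfloor$ and $K=o(\sqrt n)$. Apply Lemma 4 to every entry of its adjacency matrix, and then apply Theorem 1 with $v=\eta\mathbf 1_V$. Up to TV distance $o(1)$, the two hypotheses become
$$\mathcal N(0,I)\quad\text{and}\quad\mathcal N(\nu\mathbf 1_V^{\otimes d},I),\qquad \nu\asymp\eta^{d+2}.\tag{9}$$
This holds conditionally on $U$ and $V$, so it also holds in the partite version.

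For (a), take $K=\lfloor\eta\sqrt n\rfloor$ and apply the same Haar orthogonal matrix to every mode. This gives tensor PCA with signal strength $\nu K^{d/2}\asymp n^{d/4}\eta^{3d/2+2}$. Lemma 2(b) lowers it to $\lambda$.

For (b), lower $\nu$ until $\mathbb P(\mathcal N(\nu,1)>0)=1/2+\eta^{d+3}$. Then include the edge $\{i_1<\dots<i_d\}$ exactly when the corresponding entry is positive. ∎

## C Proof of Theorem 2

Suppose such a clustering algorithm exists. Put
$$K=\lfloor\eta\sqrt n\rfloor,\qquad q=\lfloor n/(2K)\rfloor,\qquad n_0=Kq .$$
We will solve the partite biclique problem with $n_0$ columns in $K$ blocks of size $q$. By (9) in dimension $n_0$, we may start from a tensor $\mathcal T$ with law either $\mathcal N(0,I)$ or $\mathcal N(\nu\mathbf 1_V^{\otimes d},I)$.

For a suitable $k_0\le k$, we build a tensor $\mathcal Y_0$ of side length $n'=n-(k-k_0)s$. It is standard Gaussian under the null. Under the alternative, with probability $1-o(1)$ over the auxiliary choices, it has law $\mathcal N(\mathcal X_0,I)$ with the following properties.

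- (P1) $\mathcal X_0$ has the same partition in every mode, consisting of $k_0$ clusters of size at least $s$. Its entries are at most $1$ in absolute value, and $\Delta_{\min}^2\gtrsim\eta^{6d+4}\Psi$.
- (P2) $\|\mathcal X_0\|\ge\sqrt n$. From the partition, one can compute a list of at most $n$ unit tensors that contains $\mathcal X_0/\|\mathcal X_0\|$.

**Step 1: small clusters ($s\le K$).** Let $k'=2^\ell$ be the largest power of two not exceeding $\min\{k-1,K/s\}$, and put $k_0=k'+1$. Give every block a label in $\mathbb F_2^\ell$, using each label at least $s$ times. Multiply each entry of $\mathcal T$ whose indices have labels $a_1,\dots,a_d$ by
$$(-1)^{\langle a_1,a_2\rangle+\langle a_2,a_3\rangle+\dots+\langle a_{d-1},a_d\rangle}.$$
Then pad with fresh noise to side length $n'$, which is at least $n/2\ge n_0$.

The labels divide $V$ into $k'$ clusters of size at least $s$. The other $n'-K\ge s$ indices form a background cluster with mean zero. Along any mode, two different slices of the sign pattern disagree in exactly half of their $k'^{\,d-1}$ entries. Each of them differs from the zero slice in all these entries. Hence
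$$\Delta_{\min}^2\ge\nu^2k'^{\,d-1}\gtrsim\eta^{3d+3}\min\{k,\rho\}^{d-1},$$
which gives (P1). We also have $\|\mathcal X_0\|=\nu K^{d/2}\ge\sqrt n$. Knowing which cluster is the background determines $\mathcal X_0$, so (P2) holds.

**Step 2: large clusters ($s>K$).** Put $k_0=2$. Then $n'\ge n/2+2s\ge4s$, so $\alpha=2s/n'$ is at most $1/2$. Also $\alpha q\ge1/2$.

Divide $[n']$ into $K$ groups of size at most $3q$. Let $M\in\mathbb R^{n'\times n_0}$ be block diagonal with respect to these groups and the $K$ column blocks. The entries within its blocks are i.i.d. with law $\mathrm{Bernoulli}(\alpha)-\alpha$.

The columns of $M$ are independent, and $\mathbb EMM^\top\preceq\alpha qI$. By a Chernoff bound, the largest squared column norm has expectation $O(\alpha q+\log n)$. Lemma 3 and Markov's inequality show that, with probability $1-O(\eta)$,
$$\|M\|^2\le h:=\alpha q\log^3n\lesssim\eta^{-4}/\rho .$$
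If this fails, accept the null. Otherwise apply $(M/\sqrt h)^{\otimes d}$ to $\mathcal T$ using Lemma 2(b). Under the alternative, the mean becomes
$$\mathcal X_0=\nu h^{-d/2}b^{\otimes d},\qquad b=M\mathbf 1_V .$$

Since $V$ has exactly one element in each block, the entries of $b$ are i.i.d. with law $\mathrm{Bernoulli}(\alpha)-\alpha$. Each of its two level sets has expected size at least $2s$. Since $s\to\infty$, both have size at least $s$ with probability $1-o(1)$. On this event,
$$\Delta_{\min}^2=\nu^2h^{-d}\big((1-\alpha)^2+\alpha^2\big)^{d-1}\gtrsim\eta^{6d+4}\rho^d,\qquad \|\mathcal X_0\|\ge\nu\Big(\frac{s}{4h}\Big)^{d/2}\ge\sqrt n .$$
Knowing which cluster carries the value $1-\alpha$ determines $\mathcal X_0$. Thus (P1) and (P2) hold.

**Step 3: from clustering to testing.** Split $\mathcal Y_0$ into independent copies $\mathcal Y_1$ and $\mathcal Y_2$ by Lemma 2(a). Append $k-k_0$ new groups of $s$ indices to every mode of $\mathcal Y_1$, and fill the new entries with fresh noise.

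Let $\psi$ be zero on the old indices and equal to $\ell n^d$ on the $\ell$-th new group. Add $\psi(i_1)+\dots+\psi(i_d)$ to entry $(i_1,\dots,i_d)$. This leaves differences between old clusters unchanged and separates every new cluster from all others by more than $\Delta$. By (P1), the resulting model belongs to $\mathcal P(n,k,s,\Delta)$ under the alternative.

Run the clustering algorithm and form the list in (P2) from its output. Reject the null if some tensor in the list has inner product with $\mathcal Y_2$ greater than $\log n$.

Under the null, $\mathcal Y_2$ is standard Gaussian and independent of the list. The rejection probability is at most $ne^{-(\log n)^2/2}=o(1)$. Under the alternative, with probability $1-o(1)$ the list contains a unit tensor whose inner product with $\mathcal Y_2$ has mean at least $\sqrt{n/2}$ and variance one. Both errors tend to zero, contradicting Assumption 2. ∎

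## D Proof of Theorem 3

Fix a mode and write $Y=X+E$. Let $P$ project onto the row space of $X$, which has dimension at most $k\le n/s$.

**Step 1: noise bounds.** With probability at least $1-e^{-cn}$,
$$\max_a\|E_a\|\le2\sqrt m,\qquad \|\mathcal P_{\rm off}(EE^\top)\|\lesssim\sqrt{nm},\qquad \|EP\|\lesssim\sqrt n,\tag{10}$$
where $\mathcal P_{\rm off}$ deletes the diagonal.

The first bound is Bernstein's inequality. For the second, $\|E^\top x\|^2$ is a sum of $m$ independent sub-exponential variables for each unit vector $x$. Bernstein's inequality and a net give $\|EE^\top-\mathbb EEE^\top\|\lesssim\sqrt{nm}$. The expectation is diagonal, and deleting the diagonal at most doubles the norm. The third bound follows from nets on two spheres of dimension at most $n$.

The bounds (10) imply $\|E\|\lesssim\sqrt m$. They remain valid after rows are deleted.

The directions collected for a pair $(i,j)$ are independent of rows $i,j$, and there are polynomially many of them. With probability $1-O(n^{-10})$, therefore,
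$$|\langle E_i-E_j,u\rangle|\le t\|u\|$$
for every pair and all its directions. We work on these events. All pairs within a cluster are then linked.

Now let $i,j$ lie in different clusters, and put $\delta=X_i-X_j$. It suffices to find a collected direction with
$$|\langle\delta,u\rangle|>2t\|u\|.\tag{11}$$
The separation condition gives $\|\delta\|^2\ge s^{d-1}\Delta^2$ and $\|\delta\|_\infty^2\ge\Delta^2/k^{d-1}$.

**Step 2: the cases $\Psi=k^{d-1}$ and $\Psi=\rho^{d-1}$.** In the first case, $\|\delta\|_\infty^2\ge C\log n$, so a coordinate vector satisfies (11).

In the second case, $\|\delta\|^2\ge C\sqrt m\log n$. Choose $a\ne i$ in the cluster of $i$ and $b\ne j$ in the cluster of $j$, and take $u=Y_a-Y_b$. By (10) and $n\le\sqrt m$,
$$\langle\delta,u\rangle\ge\|\delta\|^2-O(\sqrt n)\|\delta\|\ge\|\delta\|^2/2,\qquad \|u\|\le\|\delta\|+4\sqrt m .$$
These bounds imply (11).

**Step 3: the corrected Gram matrix when $\Psi=\rho^d$.** Here $\rho\le1$, so $s\ge\sqrt n$. Also $\|\delta\|^2\ge C\rho\sqrt m\log n$. Let $X',E'$ be $X,E$ without rows $i,j$.

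By (10), $N_a$ contains all other remaining rows in the cluster of $a$, and $\|X_a-X_b\|\le8\sqrt m$ for $b\in N_a$. For distinct $b,b'\in N_a$, expanding and using (10) gives
$$\langle Y_a-Y_b,Y_a-Y_{b'}\rangle=\|E_a\|^2+\langle X_a-X_b,X_a-X_{b'}\rangle+O(\sqrt{nm}).$$
The max–min of the middle term is zero, because either $b$ or $b'$ can be chosen in the cluster of $a$. Hence $\hat\sigma_a=\|E_a\|^2+O(\sqrt{nm})$.

Put $\widetilde X=X'+E'P$, which has rank at most $k$. Then
$$G-\widetilde X\widetilde X^\top=E'E'^\top-\mathrm{diag}(\hat\sigma)-E'PE'^\top .$$
For large $C_0$, this matrix has norm at most $\gamma$. Weyl's inequality gives $\mathrm{rank}\,\Pi\le k$, and the definition of $\Pi$ gives $\|(I-\Pi)\widetilde X\|^2\le2\gamma$. So $D=(I-\Pi)X'$ has rank at most $k$ and satisfies $\|D\|^2\lesssim\gamma$.

**Step 4: finding a direction.** Let $\hat\delta=\delta/\|\delta\|$. By Step 3,
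$$\sum_a\Pi_{aa}\le k,\qquad \sum_a\|D_a\|^2\lesssim k\gamma,\qquad \sum_a\langle D_a,\hat\delta\rangle^2\lesssim\gamma .$$
Each cluster retains at least $s/2$ rows. Moreover, $k/s\le\rho^2$, $\gamma\lesssim m$ and $\gamma/s\asymp\rho\sqrt m$. By averaging, every cluster has a remaining row $a$ for which all three bounds
$$\Pi_{aa}\lesssim\rho^2,\qquad \|D_a\|^2\lesssim\rho^2m,\qquad \langle D_a,\hat\delta\rangle^2\lesssim\rho\sqrt m$$
hold. Choose such rows $a$ and $b$ in the clusters of $i$ and $j$. The collected vector
$$u=Y'^\top\Pi(e_a-e_b)=\delta-(D_a-D_b)+E'^\top\Pi(e_a-e_b)$$
has $\|\Pi(e_a-e_b)\|\lesssim\rho$. Since $\|E'\hat\delta\|\lesssim\sqrt n$ and $\rho^2n\le\rho\sqrt m$, we obtain
$$\langle\hat\delta,u\rangle\ge\|\delta\|-O\big((\rho\sqrt m)^{1/2}\big)\ge\|\delta\|/2,\qquad \|u\|\le\|\delta\|+O(\rho\sqrt m).$$
Together with $\|\delta\|^2\ge C\rho\sqrt m\log n$ and $\rho\sqrt m\ge1$, this proves (11). A union bound over the $d$ modes completes the proof. ∎

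## E Technical lemmas

**Lemma 2.** Let $y\sim\mathcal N(\mu,I)$ with $\mu$ unknown.

(a) One can produce $R$ independent samples from $\mathcal N(\mu/\sqrt R,I)$.

(b) For any known matrix $H$ with $\|H\|\le1$, one can produce a sample from $\mathcal N(H\mu,I)$.

(c) If $\Gamma_1,\Gamma_2\succeq I$, then $\mathrm{TV}(\mathcal N(\mu,\Gamma_1),\mathcal N(\mu,\Gamma_2))\le\|\Gamma_1-\Gamma_2\|_{\rm F}$.

*Proof.* For (a), stack $y$ with $R-1$ fresh standard Gaussian vectors, and apply an orthogonal $R\times R$ matrix whose first column has all entries $R^{-1/2}$. For (b), return $Hy+(I-HH^\top)^{1/2}g$ with $g$ standard Gaussian.

For (c), put $H=\Gamma_1-\Gamma_2$. The two Kullback–Leibler divergences sum to $\frac12\mathrm{tr}(\Gamma_1^{-1}H\Gamma_2^{-1}H)\le\frac12\|H\|_{\rm F}^2$. Now apply Pinsker's inequality. ∎

**Lemma 3 (Tropp, 2016, Theorem 5.1).** For independent random vectors $x_z\in\mathbb R^N$,
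$$\mathbb E\Big\|\sum_zx_zx_z^\top\Big\|\le2\Big\|\sum_z\mathbb Ex_zx_z^\top\Big\|+C\log(2N)\,\mathbb E\max_z\|x_z\|^2 .$$

**Lemma 4 (after Ma and Wu, 2015).** There is an efficient randomized map that sends the bit $1$ to $\mathcal N(\eta,1)$ and a fair bit to within TV distance $e^{-c\log^2n}$ of $\mathcal N(0,1)$.

*Proof.* Let $\varphi_\mu$ be the density of $\mathcal N(\mu,1)$. Map $1$ to $\varphi_\eta$, and map $0$ to the density proportional to $(2\varphi_0-\varphi_\eta)_+$. The latter can be sampled by rejection from $\varphi_0$ with acceptance probability at least $1/2$. We stop after $n$ trials, at a TV cost of at most $2^{-n}$.

The function $2\varphi_0-\varphi_\eta$ integrates to one. Its negative part has mass at most
$$\mathbb P\big(\mathcal N(\eta,1)>(\log2)/\eta\big)\le e^{-c\log^2n}.$$
The average of $\varphi_\eta$ and $2\varphi_0-\varphi_\eta$ is $\varphi_0$, which proves the claim. ∎

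## References

Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. *COLT*. arXiv:2005.08099.

Brennan, M., Bresler, G., and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*. arXiv:1806.07508.

Bresler, G. and Harbuzova, A. (2025). Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. *COLT*. arXiv:2503.02802.

Bresler, G. and Harbuzova, A. (2026). Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.

Bunea, F., Giraud, C., Royer, M., and Verzelen, N. (2016). PECOK: a convex optimization approach to variable clustering. arXiv:1606.05100.

Even, B., Giraud, C., and Verzelen, N. (2024). Computation-information gap in high-dimensional clustering. *COLT*.

Fu, D. and Sohn, Y. (2026). Low-degree estimation thresholds in planted hypergraphs and tensor PCA. arXiv:2605.30113.

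Giraud, C. and Verzelen, N. (2019). Partial recovery bounds for clustering with the relaxed $K$-means. *Mathematical Statistics and Learning*, 1:317–374.

Han, R., Luo, Y., Wang, M., and Zhang, A. R. (2022). Exact clustering in tensor block model: Statistical optimality and computational limit. *Journal of the Royal Statistical Society Series B*, 84(5):1666–1698.

Hopkins, S. B., Shi, J., and Steurer, D. (2015). Tensor principal component analysis via sum-of-squares proofs. *COLT*. arXiv:1507.03269.

Kunisky, D., Wein, A. S., and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

Li, Z. (2025). A smooth computational transition in tensor PCA. arXiv:2509.09904.

Lou, M., Bresler, G., and Pananjady, A. (2025). Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250.

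Luo, Y. and Zhang, A. R. (2020). Open problem: Average-case hardness of hypergraphic planted clique detection. *COLT*. arXiv:2009.05870.

Luo, Y. and Zhang, A. R. (2022). Tensor clustering with planted structures: Statistical optimality and computational limits. *The Annals of Statistics*, 50(1):584–613.

Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *The Annals of Statistics*, 43(3):1089–1116.

Richard, E. and Montanari, A. (2014). A statistical model for tensor PCA. *NeurIPS*.

Tropp, J. A. (2016). The expected norm of a sum of independent random matrices: An elementary approach. In *High Dimensional Probability VII*.

Wang, M. and Zeng, Y. (2019). Multiway clustering via tensor block models. *NeurIPS*.

Zhang, A. and Xia, D. (2018). Tensor SVD: Statistical and computational limits. *IEEE Transactions on Information Theory*, 64(11):7311–7338.

Zhou, Y. and Chen, Y. (2023). Heteroskedastic tensor clustering. arXiv:2311.02306.
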